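\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem*{question-A}{Question A}
\newtheorem*{question-B}{Question B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[No Nyquist rate in hyperbolic spaces]{Patterson--Sullivan densities and the non-existence of a Nyquist rate in hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

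\begin{abstract}
In dimension $d\ge2$, each standard weighted Bergman space of the ball is shown to have sampling sets and interpolating sets of every prescribed uniform density. Thus no critical density exists, in contrast with Seip's theorem for the disk. Sharp density bounds in terms of the sampling and interpolation constants are obtained instead. The argument reconstructs a function from remote samples by the mean-value property on complex geodesics, whose volume entropy is smaller than that of the ball. A critical density also fails to exist for band-limited functions on every real hyperbolic space.
\end{abstract}

\maketitle

\section{The critical density problem}

\subsection{The critical density problem}\label{sec-problem}
Let $\D_d$ be the unit ball of $\C^d$ and $G$ its automorphism group. Let $\varrho$ be the invariant distance with $\varrho(0,v)=\log\frac{1+|v|}{1-|v|}$, and $\mu$ the invariant measure, a multiple of $(1-|v|^2)^{-d-1}dv$. Fix $\alpha>-1$ and put
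\[
k=d+1+\alpha,\qquad \tilde f(v)=(1-|v|^2)^{k/2}f(v),\qquad \|f\|=\|\tilde f\|_{L^2(\mu)} .
\]
The holomorphic functions of finite norm form the Bergman space $A^2_\alpha(\D_d)$. A set $X\subset\D_d$ is \emph{sampling} if, for some $A,B>0$ and all $f$,
\begin{equation}\label{def-sampling}
A\|f\|^2\le\sum_{v\in X}|\tilde f(v)|^2\le B\|f\|^2 .
\end{equation}
It is \emph{interpolating} if, for some $\kappa$, every $\gamma\in\ell^2(X)$ equals $\tilde f|_X$ for an $f$ with $\|f\|\le\kappa\|\gamma\|$. The best constants are denoted by $A(X)$, $B(X)$, $\kappa(X)$.

Call a \emph{weight} any bounded, compactly supported Borel function $W\ge0$ with positive integral. A sequence $\mathcal W=(W_j)$ of weights defines two densities:
\[
D^-_{\mathcal W}(X)=\liminf_{j\to\infty}\inf_{g\in G}\frac{\sum_{v\in X}W_j(gv)}{\int W_j\,d\mu},\qquad
D^+_{\mathcal W}(X)=\limsup_{j\to\infty}\sup_{g\in G}\frac{\sum_{v\in X}W_j(gv)}{\int W_j\,d\mu}.
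\]
Indicators of balls give Beurling's densities, and truncations of $\log(1/|v|)$ in the disk give Seip's. A number $D_*\in[0,\infty]$ is a \emph{critical density}, or Nyquist rate, for $\mathcal W$ if
\[
D^+_{\mathcal W}(I)\le D_*\le D^-_{\mathcal W}(S)\quad\text{for all interpolating $I$ and all sampling $S$.}
\]

Landau \cite{Landau} found the critical density for band-limited functions on $\R^m$, Seip \cite{Seip-inv} for Bergman spaces of the disk, and Lindholm \cite{Lindholm} for Fock spaces in several variables. F\"uhr, Gr\"ochenig, Haimi, Klotz and Romero \cite{FGHKR} proved a general theorem for spaces in which shells are negligible compared with balls. This excludes exponential volume growth. They state as an open problem whether a critical density always exists in that case, naming Bergman spaces and wavelets. For the ball, the problem reads as follows.

\begin{question-A}
Let $d\ge2$. Does $A^2_\alpha(\D_d)$ have a critical density for some choice of $\mathcal W$?
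\end{question-A}

Necessary conditions and sufficient conditions in the ball were obtained in \cite{Seip-91,JMT,MM}; see \cite[\S1.3]{HWZ} for a recent account. Hu, Wang and Zeng \cite{HWZ} established a critical density for exponentially decaying Bergman weights on the ball, whose boundary limits are Fock spaces. Enstad and Raum \cite{ER} proved a density theorem on unimodular groups, which gives information for sets whose hull carries an invariant probability measure. Negative examples are known when the reproducing kernel can be chosen for the purpose: see Daubechies \cite[\S4.1]{Daub} for wavelets, and Belti\c t\u a and van Velthoven \cite{BvV} for solvable groups. In Question A the kernel is the classical one and the set is arbitrary. We show that the answer is negative.

\bigskip
{\flushleft\bf I. The Patterson--Sullivan densities.}
\medskip

Bufetov and Qiu \cite{BQ,BQ2}, adapting the construction of Patterson and Sullivan, recover a harmonic function from its values on a random set $X$ by averaging against $e^{-s\varrho(u,v)}$. The mean-value property identifies the limit as $s$ decreases to the volume entropy $h$, which equals $d$ for the ball. Since the series diverges at $s=h$, only remote points of $X$ matter.

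We use their series to measure sets. Put
\[
\sigma_X(u,s)=\sum_{v\in X}e^{-s\varrho(u,v)},\qquad \bar\sigma(s)=\int e^{-s\varrho(u,v)}d\mu(v),
\]
\[
D^-(X)=\liminf_{s\to h^+}\inf_u\frac{\sigma_X(u,s)}{\bar\sigma(s)},\qquad D^+(X)=\limsup_{s\to h^+}\sup_u\frac{\sigma_X(u,s)}{\bar\sigma(s)} .
\]
If $D^-(X)=D^+(X)=D$, we say that $X$ has \emph{uniform density} $D$. Proposition \ref{prop-extremal} shows that $D^-_{\mathcal W}\le D^-\le D^+\le D^+_{\mathcal W}$ for every $\mathcal W$. Examples with a uniform density therefore deal with all $\mathcal W$ at once.

\bigskip
{\flushleft\bf II. Reconstruction along complex geodesics.}
\medskip

The main step, which resembles \cite{BQ} in its use of remote points, is a reconstruction on complex geodesics, which have entropy $1$. Take a sampling set carried by complex geodesics through one boundary point, each geodesic being used below a certain horosphere. Delete from each geodesic the points within distance $t$ of that horosphere. The mean-value property recovers the lost values from the remaining ones, at the cost of a factor $e^{(k-1)t}$ in \eqref{def-sampling}. The density, however, is multiplied by $e^{-(d-1)t}$. A sampling inequality must hold uniformly in space, so we use a deterministic quadrature estimate.

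Interpolating sets of large density are placed on widely spaced horospheres. A grid with about $U^d$ points per unit cell turns out to require a spacing of order $U$ only. The gain $U^{d-1}$ comes from the same difference of entropies.

\bigskip
{\flushleft\bf III. Other spaces.}
\medskip

Pesenson \cite{Pesenson} proved that sufficiently dense sets are sampling for band-limited functions on homogeneous manifolds. It is asked in \cite{FGHKR} whether theorems of this type can be complemented by a critical density.

\begin{question-B}
Do band-limited functions on the real hyperbolic space $\Hy^m$ have a critical density?
\end{question-B}

The answer is negative for every $m\ge2$ (Theorem \ref{thm-real}). We also obtain sampling sets of arbitrarily small lower density in every bounded homogeneous domain of dimension at least two (Theorem \ref{thm-hom}).

\subsection{Structure of the paper}
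\begin{enumerate}
\item \S\ref{sec-main} states the results for the ball.
\item \S\ref{sec-pre} introduces coordinates and computes densities.
\item \S\ref{sec-abstract} gives criteria for sampling and interpolation in an abstract setting.
\item \S\ref{sec-complex} and \S\ref{sec-real} contain the constructions in the complex and the real case.
\item \S\ref{sec-sharp} proves that the constructions in the ball are optimal.
\end{enumerate}

\section{Main results for the unit ball}\label{sec-main}

A set is \emph{separated} if the distances between its points are bounded below. It is \emph{relatively separated} if $\nu(X):=\sup_u\#(X\cap B(u,1))$ is finite. The letters $c,C$ denote positive constants depending only on the function space, unless stated otherwise.

\subsection{Comparison of densities}

\begin{proposition}\label{prop-extremal}
For every relatively separated $X$ and every weight $W$,
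\[
\inf_{g\in G}\sum_{v\in X}W(gv)\le D^-(X)\int W d\mu,\qquad D^+(X)\int Wd\mu\le\sup_{g\in G}\sum_{v\in X}W(gv).
\]
The same holds in $\Hy^m$, with $G$ the isometry group and $h=m-1$.
\end{proposition}

\subsection{Non-existence of a critical density}

\begin{theorem}\label{thm-main}
Let $d\ge2$ and $\alpha>-1$. For every $D\in(0,\infty)$, the space $A^2_\alpha(\D_d)$ has a sampling set $S$ and an interpolating set $I$, both separated and of uniform density $D$. They can be chosen so that
\[
A(S)\ge c\,D^{\frac{d+\alpha}{d-1}},\quad B(S)\le C\quad\text{if }D\le1;\qquad
\kappa(I)\le\exp\big(CD^{\frac1{d-1}}\big)\quad\text{if }D\ge1 .
\]
\end{theorem}

Applying Proposition \ref{prop-extremal} to a sampling set of density $1$ and an interpolating set of density $2$, we answer Question A.

\begin{corollary}
For $d\ge2$, there is no $\mathcal W$ for which $A^2_\alpha(\D_d)$ has a critical density.
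\end{corollary}

\subsection{Sharpness}
Necessary density conditions do exist once the constants of the set are taken into account.

\begin{theorem}\label{thm-sharp}
Let $d\ge2$ and $\alpha>-1$. Every sampling set $S$ and every interpolating set $I$ for $A^2_\alpha(\D_d)$ satisfy
\[
D^-(S)\ge c\,A(S)^{\frac{d-1}{d+\alpha}},\qquad D^+(I)\le C\log^{d-1}\big(2+\kappa(I)\big).
\]
\end{theorem}

By Theorem \ref{thm-main}, both bounds are attained up to constant factors as $A\to0$ and $\kappa\to\infty$. Both exponents vanish at $d=1$, in agreement with Seip's theorem.

\subsection{Open problems}
\begin{itemize}
\item Determine whether band-limited functions on $\Hy^2$ admit sampling sets of arbitrarily small density. In that dimension our answer to Question B comes from interpolation alone.
\item Find the analogue of Theorem \ref{thm-sharp} for symmetric domains of higher rank.
\end{itemize}

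\section{Preliminaries}\label{sec-pre}

\subsection{Horospherical coordinates}
We write both kinds of hyperbolic space as $M=N\times(0,\infty)$, with $N$ a group. The base point is $o=(0,1)$.

For $M=\Hy^m$, take the upper half-space model. Here $N=\R^{m-1}$, $h=m-1$, and we set
\[
t\cdot x=tx,\qquad E(x,y)=(1+y)^2+|x|^2 .
\]

For $M=\D_d$, the map $(z,w)\mapsto\big(\frac{2z}{w+i},\frac{w-i}{w+i}\big)$ identifies the domain $\{\Im w>|z|^2\}\subset\C^{d-1}\times\C$ with the ball. Write $w=x+i(y+|z|^2)$. Here $N=\C^{d-1}\times\R$ is the Heisenberg group, $h=d$, and
\[
(z,x)(z',x')=(z+z',\,x+x'+2\Im\langle z,z'\rangle),
\]
\[
t\cdot(z,x)=(\sqrt t\,z,tx),\qquad E(z,x,y)=(1+y+|z|^2)^2+x^2 .
\]

In both cases the left translations of $N$ and the dilations $\tau_t(n,y)=(t\cdot n,ty)$ belong to $G$. The map $n\mapsto t\cdot n$ multiplies the Lebesgue measure $dn$ by $t^h$. We normalize $d\mu=y^{-h-1}dn\,dy$. One has
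\begin{equation}\label{dist}
4y\cosh^2\big(\tfrac12\varrho(o,(n,y))\big)=E(n,y),\qquad \varrho((n,y),(n',y'))\ge|\log(y/y')| .
\end{equation}

\subsection{Bergman spaces}
Multiplication by $(2/(w+i))^k$ turns $A^2_\alpha(\D_d)$ into the space of holomorphic functions $f(z,w)$ with $\tilde f:=y^{k/2}f\in L^2(\mu)$. The modulus $|\tilde f|$ is the same in the two models. Throughout we write
\[
F=|\tilde f| .
\]
Each $g\in G$ induces a unitary weighted composition operator taking $F$ to $F\circ g$. Hence $A(X)$, $B(X)$ and $\kappa(X)$ are $G$-invariant. Cauchy's estimates at the origin and invariance give, for $0<\varrho(u,v)\le1$,
\begin{equation}\label{local}
F(u)^2+F(v)^2+\frac{|F(v)-F(u)|^2}{\varrho(u,v)^2}\le C\int_{B(u,2)}F^2d\mu .
\end{equation}
In particular, interpolating sets are separated. Sampling sets are relatively separated, as one sees by applying \eqref{def-sampling} to $gX$ and the constant function on the ball.

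\subsection{Layered sets}
Call $Z\subset N$ a \emph{grid with tile $Q$} if $Q$ is a bounded Borel set and the sets $nQ$, $n\in Z$, partition $N$. For $a>1$ put
\[
X(Z,a)=\bigcup_{j\in\Z}X_j,\qquad X_j=\tau_{a^j}(Z\times\{1\}).
\]
We use the grids $b\Z^{m-1}$ in the real case and $b\LL\times b'\Z$ in the complex case, where $\LL=\Z[i]^{d-1}$. Their tiles are $[0,b)^{m-1}$ and $[0,b)^{2d-2}\times[0,b')$. For these grids $X(Z,a)$ is separated, by \eqref{dist}.

\begin{lemma}\label{lem-density}
The set $X(Z,a)$ has uniform density $1/(|Q|\log a)$. Moreover, $(s-h)\bar\sigma(s)$ has a finite positive limit as $s\to h^+$.
\end{lemma}

\begin{proof}
Let $h<s<h+1$. Move the centre $u$ to $o$ by a translation and a dilation. The layers become $\tau_{y_j}(Z_j\times\{1\})$, where $y_{j+1}=ay_j$ and each $Z_j$ is a grid with tile $Q$. All estimates below are uniform over such configurations.

By \eqref{dist}, $e^{-\varrho(o,(n,y))}=y\,p(n,y)$ with $p=(1+e^{-\varrho})^2/E$. Thus $p\le4/E$, and $p$ extends continuously to $y=0$ by $1/E(n,0)$. The integral $K_0=\int_NE(n,0)^{-h}dn$ is finite. Scaling gives $\int_NE(n,y)^{-h}dn=K_0(1+y)^{-h}$.

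Fix $\eta>0$. The cells $\tau_{y_j}(nQ\times[1,a))$, $n\in Z_j$, are disjoint and congruent. So the layers with $y_j\ge\eta$ contribute to $\sigma_X(u,s)$ at most a constant, depending on $Q$ and $a$, times
\[
\int_{y\ge\eta}e^{-h\varrho(o,\cdot)}d\mu\le4^hK_0\int_\eta^\infty(1+y)^{-h}\frac{dy}y<\infty .
\]

A layer at height $y=y_j<\eta$ contributes $y^{s-h}|Q|^{-1}$ times the Riemann sum
\[
|y\cdot Q|\sum_{n\in y\cdot Z_j}p(n,y)^s .
\]
This sum tends to $K_0$ as $y\to0$ and $s\to h$, by dominated convergence. Indeed, $p(n,y)^s\le CE(n,0)^{-h}$, and $E(nn',0)$ is comparable to $E(n,0)$ for $n'$ in a bounded set. Finally,
\[
(s-h)\sum_{y_j<\eta}y_j^{s-h}\longrightarrow\frac1{\log a}\qquad(s\to h^+).
\]
Letting $s\to h$ and then $\eta\to0$, we get $(s-h)\sigma_X(u,s)\to K_0/(|Q|\log a)$ uniformly in $u$. The same argument with integrals gives $(s-h)\bar\sigma(s)\to K_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-extremal}}
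Let $m_s(r,t)$ be the mean of $e^{-s\varrho(u_r,\cdot)}$ over the sphere of radius $t$ about $o$, where $\varrho(o,u_r)=r$. We may take $u_r=(0,e^r)$. Then $e^{r-\varrho(u_r,(n,y))}\to y$ locally uniformly as $r\to\infty$. The function $y^h$ is harmonic for the Laplace--Beltrami operator. Its mean-value property gives
\begin{equation}\label{busemann}
e^{sr}m_s(r,t)\to1\qquad(r\to\infty,\ s\to h),
\end{equation}
uniformly for bounded $t$.

The group $G$ is unimodular. Normalize its Haar measure so that $g\mapsto go$ sends it to $\mu$. Translating $v$ to $o$ and averaging over the stabilizer of $o$, which is transitive on spheres, we find
\[
\int_GW(gv)e^{-s\varrho(gu,o)}dg=\int_MW(v')\,m_s\big(\varrho(u,v),\varrho(o,v')\big)\,d\mu(v').
\]
Let $\eps>0$. By \eqref{busemann}, the right side equals $e^{-s\varrho(u,v)}\int Wd\mu$ up to a factor in $[1-\eps,1+\eps]$, once $\varrho(u,v)$ is large and $s$ is close to $h$. The number of remaining $v\in X$ is bounded uniformly in $u$. Summing over $v$, we obtain
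\[
\Big|\int_G\sum_{v\in X}W(gv)\,e^{-s\varrho(gu,o)}dg-\sigma_X(u,s)\int Wd\mu\Big|\le\eps\,\sigma_X(u,s)\int Wd\mu+O(1),
\]
uniformly in $u$. Divide by $\int_Ge^{-s\varrho(gu,o)}dg=\bar\sigma(s)$, which tends to infinity. The first term becomes an average of $\sum_vW(gv)$ over $g$, so it lies between the infimum and the supremum. Both inequalities follow. \qed

\section{Sampling and interpolation in an abstract setting}\label{sec-abstract}

Let $M$ be a connected homogeneous Riemannian manifold and $\mu$ a multiple of its volume. A ball of radius $R$ is then covered by $Ce^{CR}$ unit balls. Let $\HH$ be a Hilbert space with a linear isometry $f\mapsto\tilde f$ into $L^2(\mu)$ whose values are continuous functions. Sampling and interpolation are defined as in \S\ref{sec-problem}, and $F=|\tilde f|$.

\subsection{Dense sets}

\begin{assumption}\label{ass-1}
For each $f\in\HH$ there is $f^*\ge0$ with $\|f^*\|_{L^2(\mu)}\le C\|f\|$ such that
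\[
F(v)\le f^*(u),\qquad|F(v)-F(u)|\le\varrho(u,v)f^*(u)\qquad\text{whenever }\varrho(u,v)\le1 .
\]
\end{assumption}

Bergman spaces satisfy this assumption by \eqref{local}. The following lemma is standard.

\begin{lemma}\label{lem-dense}
Under Assumption \ref{ass-1}:
\begin{enumerate}
\item $\sum_{v\in X}F(v)^2\le C\nu(X)\|f\|^2$ for every $X$.
\item There is $\delta_0>0$ such that $\|f\|\le2\|F\circ\pi\|_{L^2(\mu)}$ for every Borel map $\pi:M\to M$ moving points by at most $\delta_0$. In particular, relatively separated $\delta_0$-dense sets are sampling.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), average $F(v)^2\le f^*(u)^2$ over $u\in B(v,1)$ and sum. For (2), note that $\|F-F\circ\pi\|_{L^2}\le C\delta_0\|f\|$. For the last claim, let $\pi$ send each point to a nearest point of the set.
\end{proof}

\subsection{Reconstruction from remote points}
This subsection is needed only for Theorems \ref{thm-hom} and \ref{thm-real}.

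\begin{assumption}\label{ass-2}
There are bijections $R_r$ of $M$, $r>0$, with $R_1=\mathrm{id}$ and $\varrho(u,R_ru)\le C(1+|\log r|)$. For all $f$ and $u$ there is a holomorphic function $\psi_u$ on $\{\Re\eta>0\}$ such that $|\psi_u(r)|=F(R_ru)$ for $r>0$, and
\[
|\psi_u(\eta)|\le f^*(v)\qquad\text{whenever }|\arg\eta|\le\pi/3\text{ and }v\in B(R_{|\eta|}u,1).
\]
\end{assumption}

\begin{proposition}\label{prop-push}
Under Assumptions \ref{ass-1} and \ref{ass-2}, let $\Sigma$ be a relatively separated sampling set. If $\eps$ is small enough, $J=\lceil\eps^{-7/4}\rceil$, and $r_1,\dots,r_J\in[\eps,2\eps]$ are distinct, then $S=\bigcup_jR_{r_j}\Sigma$ is sampling.
\end{proposition}

\begin{proof}
Constants may depend on $\Sigma$. Each point of $M$ lies in at most $Ce^{C_1|\log r|}$ of the balls $B(R_ru,1)$, $u\in\Sigma$. So $S$ is relatively separated, which gives the upper sampling inequality. Averaging the bound of Assumption \ref{ass-2} over $v$ shows that $\psi_u$ is bounded in the sector $|\arg\eta|\le\pi/3$, and that
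\begin{equation}\label{rays}
\sum_{u\in\Sigma}\max_\pm|\psi_u(re^{\pm i\pi/3})|^2\le Ce^{C_1|\log r|}\|f\|^2 .
\end{equation}

Consider the Blaschke product of the sector,
\[
\mathcal B(\eta)=\prod_{j=1}^J\frac{\eta^{3/2}-r_j^{3/2}}{\eta^{3/2}+r_j^{3/2}} .
\]
It has modulus $1$ on the boundary rays, and $0<\mathcal B(1)\le e^{-J\eps^{3/2}}\le e^{-\eps^{-1/4}}$. Fix an integer $p>C_1$ and integrate
\[
\frac{\mathcal B(1)}{\mathcal B(\eta)}\Big(\frac{4\eta}{(1+\eta)^2}\Big)^p\frac{\psi_u(\eta)}{\eta-1}
\]
over the boundary of the sector. The residue at $1$ is $\psi_u(1)$. The residue at $r_j$ is $\psi_u(r_j)$ times a number independent of $f$ and $u$. Therefore
\[
F(u)\le C'\sum_jF(R_{r_j}u)+Ce^{-\eps^{-1/4}}\int_0^\infty\max_\pm|\psi_u(re^{\pm i\pi/3})|\,e^{-p|\log r|}\frac{dr}{1+r},
\]
where only $C'$ depends on the $r_j$. Take norms in $\ell^2(\Sigma)$. By Minkowski's inequality and \eqref{rays},
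\[
\sqrt{A(\Sigma)}\,\|f\|\le C'J\Big(\sum_{v\in S}F(v)^2\Big)^{1/2}+Ce^{-\eps^{-1/4}}\|f\| .
\]
For small $\eps$ the last term is absorbed by the left side.
\end{proof}

\subsection{Interpolation layer by layer}
Now let $M$ be a hyperbolic space, and suppose that the maps $\tilde f\mapsto\tilde f\circ\tau_t^{-1}$ define unitary operators $V_t$ on $\HH$.

\begin{lemma}\label{lem-layers}
Let $X=X(Z,a)$. Let $T_0:\ell^2(X_0)\to\HH$ be a bounded operator such that the spaces $V_{a^j}(\operatorname{ran}T_0)$, $j\in\Z$, are mutually orthogonal. Suppose that $f=T_0\gamma$ always satisfies
\[
\tilde f|_{X_0}=\gamma,\qquad\|\tilde f|_{X_l}\|_{\ell^2}\le\eps_l\|\gamma\|\quad(l\ne0),\qquad\text{where }\sum_{l\ne0}\eps_l\le\tfrac12 .
\]
Then $X$ is interpolating and $\kappa(X)\le2\|T_0\|$.
\end{lemma}

\begin{proof}
For $\gamma\in\ell^2(X)$ put $T\gamma=\sum_jV_{a^j}T_0(\gamma\circ\tau_{a^j}|_{X_0})$. By orthogonality, $\|T\|\le\|T_0\|$. The operator $\gamma\mapsto\widetilde{T\gamma}|_X$ has identity diagonal blocks, and its block $(l,j)$, $l\neq j$, has norm at most $\eps_{l-j}$. It thus differs from the identity by at most $1/2$, and has an inverse of norm at most $2$.
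\end{proof}

\section{The complex hyperbolic spaces}\label{sec-complex}

\subsection{Sampling sets}
Put $c_0=2^{-k}$ and, for $b>0$,
\[
S_b=X(b\LL\times c_0\Z,\,4)=\big\{(z,x,4^j):\ j\in\Z,\ z\in2^jb\LL,\ x\in4^jc_0\Z\big\}.
\]

\begin{proposition}\label{prop-sampling}
For every $b>0$, the set $S_b$ is sampling for $A^2_\alpha(\D_d)$, and $A(S_b)\ge c\max(1,b)^{-2(k-1)}$.
\end{proposition}

Each complex geodesic $\{z=\mathrm{const}\}$ that meets $S_b$ carries the lower part of one of Seip's regular sets \cite{Seip-reg}. Sampling first on submanifolds and then within them is a device used for Fock spaces in \cite{OSV}. The following lemma says that the lower part of a regular set also controls a function higher up.

\begin{lemma}\label{lem-line}
Let $\varphi$ be holomorphic in the upper half-plane with $\iint|\varphi|^2y^{k-2}dx\,dy<\infty$. Put $H(y)=\int_\R|\varphi(x+iy)|^2dx$. For $J\in\Z\cup\{+\infty\}$ and every integer $p\ge0$,
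\[
\sum_{j\le J+p}4^{j(k-1)}H(4^j)\le4c_0\,4^{p(k-1)}\sum_{j\le J}\sum_{l\in\Z}4^{jk}\big|\varphi\big(4^j(c_0l+i)\big)\big|^2 .
\]
\end{lemma}

\begin{proof}
By the Paley--Wiener theorem, $\varphi(\zeta)=\int_0^\infty e^{i\xi\zeta}\phi(\xi)d\xi$ and $H(y)=2\pi\int_0^\infty|\phi|^2e^{-2\xi y}d\xi$. Thus $H$ is non-increasing. This is the mean-value property: $\varphi$ on a horizontal line is the Poisson average of $\varphi$ on any lower one. It follows that $\Lambda=\sum_{j\le J}4^{j(k-1)}H(4^j)$ is finite, and that the left side in the lemma is at most $4^{p(k-1)}\Lambda$.

Since $t^2e^{-3t/2}\le1$, we also have $\int|\varphi'(x+iy)|^2dx\le y^{-2}H(y/4)$. On a segment of length $\ell$ with endpoint $\zeta_0$,
\[
\int|\varphi|^2\le2\ell|\varphi(\zeta_0)|^2+2\ell^2\int|\varphi'|^2 .
\]
Cutting the line at height $y$ into segments of length $c_0y$, we get
\[
H(y)\le2c_0y\sum_l|\varphi(y(c_0l+i))|^2+2c_0^2H(y/4).
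\]
Multiply by $y^{k-1}$ and sum over $y=4^j$, $j\le J$. The last terms contribute at most $2c_0^24^{k-1}\Lambda=\Lambda/2$, which is absorbed by the left side.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sampling}]
The upper inequality follows from Lemma \ref{lem-dense}(1). For $z\in\C^{d-1}$ put $f_z(\zeta)=f(z,\zeta+i|z|^2)$, and let $H_z$ be the corresponding function $H$. Lemma \ref{lem-line} applies to $f_z$. To see this, choose a maximum point of $F(z,\cdot,\cdot)$ in each dyadic Whitney square of the half-plane. These points form a relatively separated subset of $M$, so Lemma \ref{lem-dense}(1) bounds $\iint|f_z|^2y^{k-2}dx\,dy$.

Let $\beta=2^{-p}b\le1$, with $p\ge0$ to be chosen. Given $u=(z,x,y)$ with $4^j\le y<4^{j+1}$, let $z_0\in2^j\beta\LL$ be the corner of the lattice cube containing $z$. Set
\[
\pi(u)=\big((z,x)(z_0-z,0),\,y\big)=(z_0,\ x+2\Im\langle z,z_0\rangle,\ y).
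\]
By invariance and \eqref{dist}, $\varrho(u,\pi(u))\le C|z-z_0|/\sqrt y\le C\beta$. Take the least $p\ge0$ for which $\beta\le 1$ and $C\beta\le\delta_0$. Then $2^p\le C\max(1,b)$. By Lemma \ref{lem-dense}(2), integrating first in $x$,
\begin{align*}
\|f\|^2&\le4\sum_j(2^j\beta)^{2d-2}\sum_{z\in2^j\beta\LL}\int_{4^j}^{4^{j+1}}H_z(y)\,y^{k-d-1}dy\\
&\le C\sum_j\ \sum_{z\in2^{j-p}b\LL}4^{j(k-1)}H_z(4^j).
\end{align*}

The lattices $2^jb\LL$ are nested. For $z$ in their union, let $J(z)=\sup\{j:z\in2^jb\LL\}$. Then $z\in2^{j-p}b\LL$ exactly when $j\le J(z)+p$. Exchanging the sums and using Lemma \ref{lem-line}, we obtain
\[
\|f\|^2\le C4^{p(k-1)}\sum_z\sum_{j\le J(z)}\sum_{l}F(z,4^jc_0l,4^j)^2=C4^{p(k-1)}\sum_{v\in S_b}F(v)^2 .\qedhere
\]
\end{proof}

\subsection{Interpolating sets}
Fix $b_0$ such that $\sum_{\lambda\in\LL\setminus\{0\}}e^{-b_0^2|\lambda|^2}\le1/2$. For $U\ge1$ put
\[
\LL_U=b_0U^{-1/2}\LL,\qquad Z_U=\LL_U\times(2\pi/U)\Z .
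\]

\begin{proposition}\label{prop-interp}
There is $C_1\geq1$ such that, for $U\ge1$ and $\log a\ge C_1U$, the set $X(Z_U,a)$ is interpolating for $A^2_\alpha(\D_d)$ with $\kappa\le Ce^{2U}$.
\end{proposition}

\begin{proof}
Let $\gamma\in\ell^2(Z_U)$. For $z\in\LL_U$ put $\phi_z(\xi)=U^{-1}\sum_x\gamma(z,x)e^{-i\xi x}$. Then
\[
\int_U^{2U}e^{i\xi x}\phi_z(\xi)d\xi=\gamma(z,x),\qquad\sum_z\int_U^{2U}|\phi_z|^2d\xi=U^{-1}\|\gamma\|^2 .
\]
For $\xi\in[U,2U]$, consider the Hermitian matrix
\[
\Gamma_\xi(z,z')=e^{\xi(2\langle z,z'\rangle-|z|^2-|z'|^2)},\qquad z,z'\in\LL_U .
\]
Its entries have modulus $e^{-\xi|z-z'|^2}$, so $\|\Gamma_\xi-\mathrm{Id}\|\le1/2$ by the choice of $b_0$. Write $\phi(\xi)=(\phi_z(\xi))_z$ and define the entire function
\[
\Phi_\xi(z)=\sum_{z'\in\LL_U}\big(\Gamma_\xi^{-1}\phi(\xi)\big)_{z'}\,e^{\xi(2\langle z,z'\rangle-|z'|^2)} .
\]
It satisfies $\Phi_\xi(z)e^{-\xi|z|^2}=\phi_z(\xi)$ on $\LL_U$. The reproducing formula of the Fock space gives
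\[
\int_{\C^{d-1}}|\Phi_\xi|^2e^{-2\xi|z|^2}dz=\Big(\frac\pi{2\xi}\Big)^{d-1}\big\langle\Gamma_\xi^{-1}\phi(\xi),\phi(\xi)\big\rangle\le CU^{1-d}\|\phi(\xi)\|^2 .
\]

Define $f=T_0\gamma$ by
\[
f(z,w)=\int_U^{2U}\Phi_\xi(z)e^{i\xi w+\xi}d\xi=\int_U^{2U}\Phi_\xi(z)e^{-\xi|z|^2}e^{i\xi x}e^{\xi(1-y)}d\xi .
\]
Then $\tilde f=\gamma$ on $X_0$. Plancherel's theorem in $x$ gives
\begin{equation}\label{slice}
\int_N|f(n,y)|^2dn\le CU^{-d}e^{4U}e^{-2y}\|\gamma\|^2 .
\end{equation}
As $k>d$, it follows that $\|T_0\|\le Ce^{2U}$. The dilates $V_{a^j}f$ have $x$-spectra in the disjoint intervals $a^{-j}[U,2U]$, which gives the orthogonality required in Lemma \ref{lem-layers}.

The tile of $Z_U$ is bounded uniformly in $U$ and has measure $cU^{-d}$. Hence $\nu(X_l)\le CU^d$. By \eqref{local}, \eqref{dist} and \eqref{slice},
\[
\sum_{v\in X_l}F(v)^2\le Ce^{4U}\|\gamma\|^2\int_{e^{-2}a^l}^{e^2a^l}e^{-2y}y^{k-d-1}dy\le Ce^{4U}a^{-(k-d)|l|}\|\gamma\|^2 .
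\]
So Lemma \ref{lem-layers} applies if $\log a\ge C_1U$ with $C_1$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
By Lemma \ref{lem-density}, $S_b$ has uniform density $2^k/(b^{2d-2}\log4)$. Since $d\ge2$, this equals $D$ for a suitable $b$. If $D\le1$, then $b\ge1$. In that case $\nu(S_b)\le C$, whence $B(S_b)\le C$, and Proposition \ref{prop-sampling} gives $A(S_b)\ge cD^{(k-1)/(d-1)}$.

The set $X(Z_U,a)$ has uniform density $U^d/(2\pi b_0^{2d-2}\log a)$. Take $U=C_2\max(1,D^{1/(d-1)})$, and choose $a$ so that this density is $D$. If $C_2$ is large, then $\log a\ge C_1U$, and Proposition \ref{prop-interp} completes the proof. \qed

\subsection{Bounded homogeneous domains}
Let $M$ be a bounded homogeneous domain, with Bergman kernel $K$ and the Bergman metric. For the unweighted Bergman space $A^2(M)$, put $\tilde f(v)=f(v)K(v,v)^{-1/2}$ and $d\mu=K(v,v)dv$.

\begin{theorem}\label{thm-hom}
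Let $d=\dim M\ge2$. For every $D>0$ there is a sampling set $S$ for $A^2(M)$ such that every continuous weight $W$ satisfies
\[
\inf_{g\in\operatorname{Aut}M}\sum_{v\in S}W(gv)\le D\int Wd\mu .
\]
\end{theorem}

\begin{proof}
By \cite{VGP}, $M$ is biholomorphic to a Siegel domain
\[
\{(z,w)\in\C^{d_2}\times\C^{d_1}:\ y:=\Im w-\Phi(z,z)\in\Omega\},
\]
on which a solvable group $P$ of affine automorphisms acts transitively. Here $\Omega$ is an open convex cone and $\Phi$ is a vector-valued Hermitian form. For $\Re\eta>0$ put $R_\eta(z,w)=(z,w+i(\eta-1)y)$. These maps commute with $P$, so $\varrho(u,R_\eta u)$ does not depend on $u$. Also $R_{\eta r}=R_\eta R_r$ for $r>0$. Hence $\varrho(u,R_ru)\le C(1+|\log r|)$, and $\varrho(R_\eta u,R_{|\eta|}u)\le C$ for $|\arg\eta|\le\pi/3$.

The Heisenberg translations and the dilations $(z,w)\mapsto(\sqrt tz,tw)$ show that $K(u,u)$ depends on $y$ only, and is homogeneous of degree $-(d+d_1)$ in $y$. For $r>0$, the map $R_r$ has real Jacobian $r^{d_1}$. Therefore
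\begin{equation}\label{push-mu}
\int W\circ R_r\,d\mu=r^d\int Wd\mu .
\end{equation}
By homogeneity and Cauchy's estimates, Assumptions \ref{ass-1} and \ref{ass-2} hold with
\[
f^*(u)=C\|F\|_{L^2(B(u,C))},\qquad\psi_u(\eta)=\eta^{(d+d_1)/2}f(R_\eta u)K(u,u)^{-1/2}.
\]

Fix a separated $\delta_0$-dense set $\Sigma$. The counting measures of the sets $g\Sigma$, $g\in P$, have a vaguely compact closed convex hull. Since $P$ is solvable, it fixes a point of this hull. By transitivity, that point is $\lambda_0\mu$ for some constant $\lambda_0$. Thus $\inf_{g\in P}\sum_{u\in\Sigma}W'(gu)\le\lambda_0\int W'd\mu$ for every continuous weight $W'$.

Let $S$ be the sampling set of Proposition \ref{prop-push}, and take $W'=\sum_jW\circ R_{r_j}$. By \eqref{push-mu},
\[
\inf_{g\in P}\sum_{v\in S}W(gv)\le\lambda_0\lceil\eps^{-7/4}\rceil(2\eps)^d\int Wd\mu .
\]
The factor before the integral tends to $0$ with $\eps$, because $d\ge2$.
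\end{proof}

\section{The real hyperbolic spaces}\label{sec-real}

\subsection{Main result for real hyperbolic spaces}
Let $m\ge2$, $h=m-1$ and $\omega>0$. The space $PW_\omega\subset L^2(\Hy^m,\mu)$ of band-limited functions is the spectral subspace of $-\Delta$ for the interval $[h^2/4,\,h^2/4+\omega^2]$. Here $\tilde f=f$.

\begin{theorem}\label{thm-real}
\leavevmode
\begin{enumerate}
\item For $m\ge3$, $PW_\omega$ has separated sampling sets of arbitrarily small uniform density.
\item For $m\ge2$, $PW_\omega$ has separated interpolating sets of arbitrarily large uniform density.
\item For $m\ge2$, there is no $\mathcal W$ for which $PW_\omega$ has a critical density.
\end{enumerate}
\end{theorem}

\subsection{Sampling sets}

\begin{lemma}\label{lem-PW}
The space $PW_\omega$ satisfies Assumptions \ref{ass-1} and \ref{ass-2}, with $R_r(x,y)=(x,ry)$.
\end{lemma}

\begin{proof}
For $t>h$, let $\mathcal P_t$ be the operator with kernel $c_t\cosh^{-t}\varrho(u,v)$, normalized to have integral $1$ in each variable. It is a contraction on $L^2(\mu)$. Being a radial convolution, it is a function of $\Delta$ \cite{Helgason}. Its multiplier at $h^2/4+\lambda^2$ is the integral of the kernel against the spherical function $\varphi_\lambda$. We have $|\varphi_\lambda|\le1$, and $\varphi_\lambda\to1$ at the origin uniformly for $\lambda\in[0,\omega]$. The kernel concentrates on the diagonal as $t\to\infty$. So we can fix $t$ for which the multiplier is at least $1/2$ for all $\lambda\in[0,\omega]$.

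Every $f\in PW_\omega$ is then $\mathcal P_tf_1$ with $\|f_1\|\le2\|f\|$. Put $f_2=\mathcal P_t|f_1|$. Then
\[
\|f_2\|\le2\|f\|,\qquad|f|\le f_2,\qquad|\nabla f|\le tf_2,\qquad f_2(v)\le e^{t\varrho(u,v)}f_2(u).
\]
Thus Assumption \ref{ass-1} holds with $f^*=Cf_2$. Next,
\[
\cosh\varrho\big((x,y),(x',y')\big)=\frac{y}{2y'}+\frac{y'^2+|x-x'|^2}{2y'}\cdot\frac1y .
\]
Replacing $y$ by $e^{i\theta}y$, $|\theta|<\pi/2$, gives a number whose real part is $\cos\theta$ times the original one. So $f=\mathcal P_tf_1$ extends holomorphically to $\Re y>0$, with
\[
|f(x,e^{i\theta}y)|\le(\cos\theta)^{-t}f_2(x,y).
\]
Assumption \ref{ass-2} holds with $\psi_{(x,y)}(\eta)=f(x,\eta y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-real}(1)]
Fix $\beta>0$ and $a>1$ such that $\Sigma=X(\beta\Z^h,a)$ is $\delta_0$-dense, hence sampling. In Proposition \ref{prop-push}, choose the $r_j$ so that no ratio of two of them is a power of $a$. The sets $R_{r_j}\Sigma=\tau_{r_j}X(r_j^{-1}\beta\Z^h,a)$ are then disjoint, and their union $S$ is separated. By Lemma \ref{lem-density}, $S$ has uniform density
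\[
\sum_j\frac{r_j^h}{\beta^h\log a}\le C\eps^{h-7/4}.
\]
This tends to $0$ with $\eps$ when $h\ge2$.
\end{proof}

\subsection{Interpolating sets}
Let $\Omega=[\omega/2,\omega]$, and let $K_{i\lambda}$ be the modified Bessel function. We use the following classical facts, see \cite{Lebedev}. Uniformly for $\lambda\in\Omega$,
\begin{equation}\label{bessel}
\begin{aligned}
K_{i\lambda}(r)&=\Re\big(\Gamma(i\lambda)e^{i\lambda\log(2/r)}\big)+O(r^2)&&(r\to0),\\
K_{i\lambda}(r)&=\sqrt{\pi/(2r)}\,e^{-r}\big(1+O(1/r)\big)&&(r\to\infty).
\end{aligned}
\end{equation}
The function $y^{h/2}e^{ix\cdot\xi}K_{i\lambda}(|\xi|y)$ is an eigenfunction of $-\Delta$ with eigenvalue $h^2/4+\lambda^2$. The Kontorovich--Lebedev Plancherel formula reads
\[
\int_0^\infty\Big|\int_\Omega\phi(\lambda)K_{i\lambda}(r)d\lambda\Big|^2\frac{dr}r=\int_\Omega|\phi(\lambda)|^2\frac{\pi^2\,d\lambda}{2\lambda\sinh\pi\lambda}.
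\]
Consequently, for the cube $Q_U=[U,2U]^h$, the formula
\begin{equation}\label{synthesis}
f(x,y)=y^{h/2}\int_{Q_U}\int_\Omega e^{ix\cdot\xi}K_{i\lambda}(|\xi|y)\,\phi(\xi,\lambda)\,d\lambda\,d\xi
\end{equation}
defines a bounded operator from $L^2(Q_U\times\Omega)$ to $PW_\omega$.

\begin{lemma}\label{lem-biorth}
Let $U$ be large and $r\in[U,2\sqrt h\,U]$. There is $\phi_r\in L^2(\Omega)$, measurable in $r$, such that $\|\phi_r\|\le Ce^{2r}$ and
\[
\int_\Omega\phi_r(\lambda)K_{i\lambda}(rU^{-2j})d\lambda=\delta_{j0}\qquad\text{for all }j\ge0 .
\]
\end{lemma}

\begin{proof}
Put $t_0=0$ and $t_j=\log(2U^{2j}/r)$ for $j\ge1$. Then $t_{j+1}-t_j\ge\frac12\log U$. Fix a smooth $\chi_0$ with integral $1$, supported inside $\Omega$. Define
\[
\Psi_0=\sqrt{2r/\pi}\,e^rK_{i\lambda}(r);\qquad\Psi_j=K_{i\lambda}(rU^{-2j}),\quad\chi_j=\frac{2\chi_0e^{-i\lambda t_j}}{\Gamma(i\lambda)}\quad(j\ge1).
\]
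Since the $t_j$ are separated by at least $1$, $(\chi_j)_{j\ge0}$ is a Bessel sequence in $L^2(\Omega)$ with a bound independent of $U$ and $r$.

Consider the matrix $\mathcal M_{jl}=\int\Psi_j\chi_l\,d\lambda$. The error terms in \eqref{bessel} are $O(1/U)$ for $\Psi_0$ and $O(U^{2-4j})$ for $\Psi_j$. They contribute to $\mathcal M$ a matrix of Hilbert--Schmidt norm $O(1/U)$. After two integrations by parts, the main terms contribute $1$ for $j=l=0$, then $1+O(t_j^{-2})$ for $j=l\ge1$, and $O(|t_j-t_l|^{-2})$ for $j\ne l$. By Schur's test, $\|\mathcal M-\mathrm{Id}\|\le1/2$ for large $U$. It remains to put
\[
\phi_r=\sqrt{2r/\pi}\,e^r\sum_l(\mathcal M^{-1})_{l0}\,\chi_l .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-real}(2) and (3)]
Let $U$ be a large integer, $a=U^2$ and $Z=(2\pi/U)\Z^h$. For $\gamma\in\ell^2(Z)$ put $\hat\gamma(\xi)=U^{-h}\sum_x\gamma(x)e^{-ix\cdot\xi}$. Define $f=T_0\gamma$ by \eqref{synthesis} with $\phi(\xi,\lambda)=\hat\gamma(\xi)\phi_{|\xi|}(\lambda)$. Then
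\[
f(x,a^l)=a^{lh/2}\int_{Q_U}e^{ix\cdot\xi}\hat\gamma(\xi)\,q_l(|\xi|)\,d\xi,\qquad q_l(r)=\int_\Omega\phi_r(\lambda)K_{i\lambda}(ra^l)d\lambda .
\]
By Lemma \ref{lem-biorth}, $q_0=1$ and $q_l=0$ for $l<0$. So $f=\gamma$ on $X_0$, and $f$ vanishes on all lower layers. For $l>0$, \eqref{bessel} gives $|q_l(r)|\le Ce^{2r-ra^l}\le Ce^{-a^l}$. Since $a^lZ\subset Z$, Parseval's identity yields
\[
\|f|_{X_l}\|_{\ell^2}\le Ca^{lh/2}e^{-a^l}\|\gamma\|\qquad(l>0).
\]
For large $U$ these factors sum to less than $1/2$. The dilates of $f$ have $x$-spectra in the disjoint cubes $a^{-j}Q_U$. By Lemma \ref{lem-layers}, $X(Z,a)$ is interpolating. Its uniform density $(U/2\pi)^h/(2\log U)$ tends to infinity with $U$. This proves (2).

For every $m\ge2$, Lemmas \ref{lem-PW}, \ref{lem-dense} and \ref{lem-density} provide a sampling set of finite uniform density. So (3) follows from (2) and Proposition \ref{prop-extremal}.
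\end{proof}

\section{Sharpness of the constructions}\label{sec-sharp}

We prove Theorem \ref{thm-sharp}, working in the ball. Write $q(v)=1-|v|^2$, which is comparable to $e^{-\varrho(0,v)}$. The mean-value property gives $|f(0)|^2\le C_0\|f\|^2$. Since $k>d$, every relatively separated $X$ satisfies
\begin{equation}\label{tail}
\lim_{R\to\infty}\ \sup_{g\in G}\sum_{v\in gX\setminus B(0,R)}q(v)^k=0 .
\end{equation}

\subsection{The lower bound for sampling sets}
Let $S$ be sampling, and define $\delta$ by $\delta^{k-1}=A(S)/C_0$. For $v\ne0$ put
\[
b_v(\zeta)=\frac{|v|-\langle\zeta,v/|v|\rangle}{1-\langle\zeta,v\rangle},
\]
and let $b_0(\zeta)=\zeta_1$. Then $|b_v|\le1$, $b_v(v)=0$ and $b_v(0)=|v|$.

Fix $g\in G$. Let $f$ be the product of the $b_v$ over the finitely many $v\in gS$ with $q(v)>\delta$. The sampling inequality for $gS$ gives
\[
1-\sum_{v\in gS,\ q(v)>\delta}q(v)\le|f(0)|^2\le C_0\|f\|^2\le\delta^{1-k}\sum_{v\in gS,\ q(v)\le\delta}q(v)^k .
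\]
Thus $\sum_{v\in S}W(gv)\ge1$ for all $g$, where $W=\min(q,\delta^{1-k}q^k)$. Apply Proposition \ref{prop-extremal} to the restrictions of $W$ to large balls and use \eqref{tail}. This gives $D^-(S)\int Wd\mu\ge1$. Finally, as $1<d<k$,
\[
\int Wd\mu\le C\int_0^\infty\min(t,\delta^{1-k}t^k)\,t^{-d-1}dt\le C\delta^{1-d}.
\]
Hence $D^-(S)\ge cA(S)^{(d-1)/(k-1)}$, which is the first inequality of Theorem \ref{thm-sharp}. \qed

\subsection{Interpolation nodes on a divisor}
Let $\Theta$ be the invariant K\"ahler form of the ball and $dd^c=\frac i\pi\partial\bar\partial$. For a holomorphic $f\not\equiv0$, the positive measure $\theta_f=dd^c\log|f|\wedge\Theta^{d-1}$ is a constant multiple of the invariant area of the divisor of $f$. It is also a constant multiple of the invariant Laplacian of $\log|f|$.

The next proof uses a standard device of pluripotential theory. Defining functions built from interpolants appear, for instance, in \cite{BL}.

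\begin{lemma}\label{lem-divisor}
Let $I$ be interpolating and $L=\log(2+\kappa(I))$. For every holomorphic $f\not\equiv0$ and every $u\in\D_d$,
\[
\#\{v\in I\cap B(u,\log\tfrac53):f(v)=0\}\le CL^{d-1}\,\theta_f\big(B(u,\log7)\big).
\]
\end{lemma}

\begin{proof}
By invariance we may assume $u=0$. The two balls are then $\{|\zeta|<1/4\}$ and $\{|\zeta|<3/4\}$. Let $Y$ be the set being counted.

For $v\in Y$, interpolation gives a holomorphic $g_v$ with $g_v(v')=\delta_{vv'}$ on $Y$ and $|g_v|\le Ce^L$ on $\{|\zeta|\le7/8\}$. By Cauchy's estimates, the points of $Y$ are $ce^{-L}$-separated, so $\#Y\le Ce^{2dL}$. Consider the plurisubharmonic function
\[
\phi(\zeta)=\frac12\log\Big(\Big|1-\sum_{v\in Y}g_v(\zeta)\Big|^2+\sum_{v\in Y}|g_v(\zeta)|^2|\zeta-v|^2\Big).
\]
It is continuous off $Y$, and $\phi=\log|\zeta-v|+O(1)$ near each $v\in Y$. For $|\zeta|\ge1/2$,
\[
1\le\Big|1-\sum g_v\Big|+\sum|g_v|\le4(\#Y+1)^{1/2}e^{\phi}.
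\]
Therefore $|\phi|\le CL$ on $\{1/2\le|\zeta|\le3/4\}$.

Put $\chi=C'L(|\zeta|^2-2/5)$. For $C'$ large, $\chi<\phi$ on $\{|\zeta|=1/2\}$ and $\chi>\phi$ on $\{|\zeta|=3/4\}$. Let $\psi$ equal $\phi$ inside the first sphere, $\max(\phi,\chi)$ between the spheres, and $\chi$ outside the second. Then $\psi$ is plurisubharmonic.

Let $T=dd^c\log|f|$. We use two facts from \cite[Chapter III, \S\S4, 5, 7]{Demailly}. First, since $\psi$ is locally bounded off a finite set, $T\wedge(dd^c\psi)^{d-1}$ is a well-defined positive measure. Second, since $\psi=\log|\zeta-v|+O(1)$ near $v\in Y$, its mass at $v$ is the Lelong number of $T$. This number is the order of vanishing of $f$ at $v$, so it is at least $1$. As $\psi=\chi$ near $\{|\zeta|=3/4\}$, Stokes' theorem gives
\[
\#Y\le\int_{|\zeta|<3/4}T\wedge(dd^c\psi)^{d-1}=\int_{|\zeta|<3/4}T\wedge(dd^c\chi)^{d-1}\le CL^{d-1}\theta_f(\{|\zeta|<3/4\}).\qedhere
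\]
\end{proof}

\subsection{The upper bound for interpolating sets}
Let $I$ be interpolating and $d<s<d+1$. Choose $R$, depending on $I$, such that the supremum in \eqref{tail} for $X=I$ is at most $1/(4C_0\kappa(I)^2)$.

Fix $g\in G$. Interpolation gives $f_1$ equal to $1$ on $gI\setminus B(0,R)$, with $\|f_1\|^2\le1/(4C_0)$. The function $f=1-f_1$ vanishes on $gI\setminus B(0,R)$, and satisfies $|f(0)|\ge1/2$ and $\|f\|\le C$. By \eqref{local}, $\log|f(v)|\le C(1+\varrho(0,v))$.

Let $\mathcal A(t)\le Ce^{dt}$ be the area of a sphere of radius $t$. By the Green--Jensen formula, the mean of $\log|f|$ over the sphere of radius $r$ about $0$ equals
\[
\log|f(0)|+c\int_0^r\frac{\theta_f(B(0,t))}{\mathcal A(t)}\,dt .
\]
It follows that $\mathcal N(r):=\int_0^re^{-dt}\theta_f(B(0,t))\,dt\le C(1+r)$. By Fubini's theorem,
\[
\int e^{-s\varrho(0,v)}d\theta_f(v)=s(s-d)\int_0^\infty e^{-(s-d)r}\mathcal N(r)\,dr\le\frac C{s-d}.
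\]

Apply Lemma \ref{lem-divisor} to $gI$, multiply by $e^{-s\varrho(0,u)}$ and integrate against $d\mu(u)$. Adding the points of $gI$ in $B(0,R)$, we obtain
\[
\sigma_I(g^{-1}0,s)\le\#\big(gI\cap B(0,R)\big)+\frac{CL^{d-1}}{s-d}.
\]
The first term is bounded uniformly in $g$, and $\bar\sigma(s)\ge c/(s-d)$ by Lemma \ref{lem-density}. Hence $D^+(I)\le CL^{d-1}$. This completes the proof of Theorem \ref{thm-sharp}. \qed

\end{document}
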